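\documentclass[english]{amsart}
\usepackage{amsfonts,amssymb,amsmath,a4wide}

\def\Zm{{\mathbb Z}}
\def\Rm{{\mathbb R}}
\def\Tm{{\mathbb T}}
\def\Qm{{\mathbb Q}}
\def\lto{\longrightarrow}
\def\lmto{\longmapsto}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\eps{\varepsilon}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mW}{\mathcal{W}}
\newenvironment{stmt}[1]{\par\medskip\noindent\textsc{#1 }\begin{itshape}}{\end{itshape}\par\medskip}

\title{The completeness of the devil's staircase in families of twist maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Aubry's completeness conjecture for area preserving twist maps outside a set of infinite codimension. If a generic potential, or almost any potential, is added to a finite dimensional family of twist maps, then for every value of the parameter the cantori fill a set of zero area, and the devil's staircase is complete wherever there is no invariant circle. No hyperbolicity is assumed. As a corollary, for almost every potential, the Frenkel-Kontorova chain has these properties at all values of the coupling constant.
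\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
We write $\Tm$ for $\Rm/\Zm$, and we do not distinguish between objects defined on $\Tm$ and $1$-periodic objects defined on $\Rm$. The Lebesgue measure of a subset $E$ of $\Rm$, of $\Tm$ or of the annulus $\Tm\times\Rm$ is written $|E|$. The functions $\cos 2\pi x,\ \sin 2\pi x,\ \cos 4\pi x,\dots$ are called $e_1,e_2,e_3,\dots$

\subsection{}\label{hyp}
A generating function is a function $S:\Rm^2\lto\Rm$ with the following properties:\\
$i.$ It is $C^2$, and $S(x+1,x'+1)=S(x,x')$.\\
$ii.$ There is a constant $b>0$ such that $\partial_{12}S\leq -b$.\\
The relations $p=-\partial_1S(x,x')$ and $p'=\partial_2S(x,x')$ then define an area preserving twist diffeomorphism $\phi:(x,p)\lmto(x',p')$ of $\Tm\times\Rm$. Given a potential $V\in C^2(\Tm)$, we denote by $S+V$ the generating function $S(x,x')+V(x)$.

\subsection{}
The main example is the Frenkel-Kontorova chain
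$$
S(x,x')=\frac12(x'-x)^2+kV(x),
$$
where $k$ is the coupling constant. For $V=\cos2\pi x$, the map $\phi$ is the standard map.

\subsection{}\label{defalpha}
For each irrational number $\omega$, the map $\phi$ has an Aubry-Mather set $K_\omega$ of rotation number $\omega$, see \ref{facts}. It is either an invariant circle or a Cantor set, and in the second case we call it a cantorus. Mather's function
$$
\alpha(c)=\alpha_S(c)=-\lim_{n\to\infty}\frac1n\min_{x_0,\dots,x_n}\sum_{i=0}^{n-1}\big(S(x_i,x_{i+1})-c(x_{i+1}-x_i)\big)
$$
is convex and $C^1$. Its derivative $\rho(c)=\alpha'(c)$ is the rotation number associated with the cohomology class $c$. The graph of $\rho$ is the devil's staircase. Each irrational value is taken once, while a rational value is taken on an interval, called a plateau. We set
$$
I=\{c\ :\ \rho(c)\notin\Qm\},\qquad \mC=\{c\in I\ :\ K_{\rho(c)}\text{ is a cantorus}\},
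$$
and we say that $S$ is \emph{complete} if $|\mC|=0$. We will see in \ref{area} that this holds if and only if the union of all cantori has zero area.

\subsection{}
When $\phi$ has no invariant circle winding around the annulus, completeness means that the plateaus have full measure. The conjecture that the staircase of a pinned chain is complete in this sense goes back to Aubry \cite{Au}. The corresponding statement in transport theory is that the resonance zones fill the phase space. It comes from MacKay, Meiss and Percival \cite{MMP} and from Chen \cite{Ch}, who related these areas to the staircase, see \cite{Me}.

The rigorous general results that we know of rest on hyperbolicity. MacKay proved that hyperbolic cantori have dimension zero \cite{Mk}. Recently, Shi and Xue \cite{SX} proved Aubry's conjecture when the set of all minimal configurations is uniformly hyperbolic. They also proved that the plateaus do not have full measure when there is a set of positive measure of KAM circles. Hyperbolicity describes strongly pinned chains. It is not available for the maps in which circles and cantori coexist, or in which a circle is breaking, and a family such as $k\lmto kV$ passes through these regimes.

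\subsection{}\label{family}
By a family, we mean generating functions $S_t$, $t\in\Rm^d$, such that $S_t(x,x')$ is $C^2$ in $(t,x,x')$ and such that the constant $b$ of \ref{hyp} is locally uniform in $t$. The case $d=0$ is that of a single map. By a random potential, we mean a series
$$
V=\sum_{i\geq1}\xi_ie_i
$$
which converges almost surely in $C^2(\Tm)$, and whose coefficients $\xi_i$ are independent random variables with absolutely continuous laws. For instance, $\xi_i$ can be uniform in $[-\delta e^{-i^2},\delta e^{-i^2}]$. The potential is then an entire function, and it is as small as we wish.

\subsection{}\label{main}
\begin{stmt}{Theorem}
Let $S_t$ be a family, and let $\mG$ be the set of potentials $V\in C^2(\Tm)$ such that $S_t+V$ is complete for every $t\in\Rm^d$.\\
i. Every random potential belongs to $\mG$ almost surely.\\
ii. The set $\mG\cap C^r(\Tm)$ is a dense $G_\delta$ of $C^r(\Tm)$ for $2\leq r\leq\infty$.
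\end{stmt}
\noindent
Since $i.$ applies to all the families $S_t+V_0$, the set $\mG$ is prevalent in the sense of \cite{HSY}, in the smooth and in the analytic classes. The conclusion holds for every $t$, whereas a statement about typical maps combined with Fubini's theorem would only give almost every $t$. As $d$ is arbitrary, the maps which are not complete are avoided by typical families of any dimension. This is what we mean by infinite codimension.

\subsection{}
Let us spell out what is obtained for $V\in\mG$ and for any $t$. Almost every minimal orbit, with respect to area, lies on an invariant circle, see \ref{Gdelta}. If $\Omega$ is an interval of rotation numbers for which no $K_\omega$ is a circle, as in a Birkhoff region of instability, then
$$
\sum_{r\in\Omega\cap\Qm}|\rho^{-1}(r)|=|\rho^{-1}(\Omega)|.
$$
In particular, the staircase is complete in the sense of Aubry for all the values of $t$ at which there is no invariant circle.

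\subsection{}\label{cor}
\begin{stmt}{Corollary}
Let $V$ be a random potential. Almost surely, the generating functions
$$
\frac12(x'-x)^2+kV(x)\qquad\text{and}\qquad\frac12(x'-x)^2+k\cos2\pi x+V(x)
$$
are complete for all $k\in\Rm$.
\end{stmt}
\noindent
So there are arbitrarily small analytic perturbations of the standard family along which the conjecture holds for all $k$. We do not prove it for the standard family itself, and our method does not decide whether a map given in advance is complete.

\subsection{}
The starting point is the idea used by Bernard in \cite{B} to study twist maps through the forced Burgers equation. One replaces the solutions $u$ of the Hamilton-Jacobi equation by the entropy solutions $y=c+\partial_xu$, whose $L^1$ distances are areas in the annulus. The periodic entropy solutions form an increasing family indexed by their average $c$, so that the parameter $c$ is itself an area. We differentiate this family with respect to $c$. With an estimate due to Evans and Gomes \cite{EG}, this shows that the Mather measure is absolutely continuous for almost all $c\in I$.

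If $S$ is not complete, there are thus many cantori of positive length. The atoms near a gap of such a cantorus can slide at very small cost, and this makes $\alpha$ singular as a function of the potential. Different cantori produce singularities in independent directions, infinitely many in all, and this is why the codimension is infinite. The use of the convexity of $\alpha$ in the potential to prove generic properties is due to Ma\~n\'e \cite{Mn}, and to Bernard and Contreras \cite{BC} in the case of families. Our test configurations are inserted in Percival's functional. They switch between two minimal orbits at times when these are close, as is usual in Mather's work, see \cite{MF}.

\subsection{}
Section \ref{HJ} collects the variational material, and section \ref{E} deals with entropy solutions and area. The singularities created by cantori are described in section \ref{slide}. The Theorem and its Corollary are proved in section \ref{fam}.

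\section{Minimal orbits and the discrete Hamilton-Jacobi equation}\label{HJ}

In this section and in the next two, the generating function $S$ is fixed.

\subsection{}\label{facts}
A sequence $(x_i)_{i\in\Zm}$ is minimal if each of its finite pieces minimizes $\sum S(x_i,x_{i+1})$ among the pieces with the same ends. The points $(x_i,-\partial_1S(x_i,x_{i+1}))$ then form an orbit of $\phi$, also called minimal. We use the following classical results, see \cite{AL}, \cite{Ba}, \cite{MF}, and \cite{M} for $iv$.\\
$i.$ Each minimal sequence has a rotation number $\omega$, and $|x_i-x_0-i\omega|\leq1$.\\
$ii.$ If $\omega$ is rational, the recurrent minimal orbits of rotation number $\omega$ are periodic, and their union meets each vertical at most once.\\
$iii.$ If $\omega$ is irrational, the recurrent minimal orbits of rotation number $\omega$ form a compact graph $K_\omega$ over a subset of $\Tm$, and each of them is dense in $K_\omega$. There is a strictly increasing right continuous function $h$, with $h(\theta+1)=h(\theta)+1$, such that all the sequences $h(\theta+i\omega)$ are minimal and such that $K_\omega$ is the closure of the union of the corresponding orbits. This hull function is unique up to a translation of $\theta$. It is continuous if and only if $K_\omega$ is a circle.\\
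$iv.$ The function $\alpha$ is $C^1$. If $\omega$ is irrational, there is exactly one $c$ such that $\rho(c)=\omega$, and
$$
\int_0^1S(h(\theta),h(\theta+\omega))\,d\theta=c\omega-\alpha(c).
$$

\subsection{}\label{hull}
For $c\in I$, we denote by $h_c$ the hull function of $\omega=\rho(c)$, and by $\Psi_c$ the continuous non-decreasing function such that $\Psi_c(h_c(\theta))=\theta$. We fix the translation by requiring $\Psi_c(0)=0$. The Mather measure $\mu_c=d\Psi_c$ is the image of $d\theta$ by $h_c$, and its support is the projection of $K_\omega$. The gaps are the nonempty intervals $(h_c(\theta-),h_c(\theta))$.

Take $\theta<\theta'\leq\theta+1$ and set $w_i=h_c(\theta'+i\omega)-h_c(\theta+i\omega)$. Subtracting the equations $\partial_2S(x_{-1},x_0)+\partial_1S(x_0,x_1)=0$ of the two sequences, we bound $b(w_{-1}+w_1)$ by a constant times $w_0$. Hence
\begin{equation}\label{lip}
w_{\pm1}\leq\Lambda w_0,
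\end{equation}
where $\Lambda\geq1$ depends only on $S$ and on a bound for $|c|$. In particular, if $h_c$ has a jump of size at least $\Lambda\eta$ at $\theta$, then it has a jump of size at least $\eta$ at $\theta+\omega$.

\subsection{}\label{LO}
Let $\mU_c$ be the set of continuous functions $U$ on $\Rm$ such that $U(x+1)=U(x)+c$. It is preserved by the Lax-Oleinik operator
$$
\mL U(x')=\min_{x}\big(U(x)+S(x,x')\big),
$$
which does not increase uniform distances. A minimizer $x$ satisfies $S(x,x')\leq S(x\pm1,x')\pm c$. By the twist condition, this implies $|x'-x|\leq D$, where $D$ depends only on bounds for $|c|$, $1/b$ and $|\partial_1S(x,x)|$. As a consequence, there is a constant $M(c)$, locally bounded in $c$ and independent of $U\in\mU_c$, such that $\mL U(x)-M(c)x^2/2$ is concave. The function $\mL U$ is then $(|c|+M(c))$-Lipschitz.

\subsection{}\label{monotone}
The following statement is known, see \cite{KO}, \cite{JKM}, \cite{B}, and \cite{AZ} for twist maps. We include a short proof.

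\begin{stmt}{Proposition}
There are functions $U_c\in\mU_c$, $c\in\Rm$, such that $U_c(0)=0$, $\mL U_c=U_c-\alpha(c)$, and such that $U_{c'}-U_c$ is non-decreasing whenever $c<c'$.
\end{stmt}

\begin{proof}
Let us check that $\mL\tilde U-\mL U$ is non-decreasing if $\tilde U-U$ is. Take $x_1<x_2$. Let $a$ be a minimizer for $\mL\tilde U(x_2)$, and $a'$ a minimizer for $\mL U(x_1)$. We want
$$
\mL\tilde U(x_1)+\mL U(x_2)\leq\tilde U(a)+S(a,x_2)+U(a')+S(a',x_1).
$$
If $a\leq a'$, test the first minimum with $a$ and the second with $a'$, and use $\partial_{12}S<0$. If $a>a'$, test the first with $a'$ and the second with $a$, and use the monotonicity of $\tilde U-U$.

Now consider the families $(U_c)$ such that $U_c\in\mU_c$ is $(|c|+M(c))$-Lipschitz, vanishes at $0$, and such that $U_{c'}-U_c$ is non-decreasing for $c<c'$. They form a convex set, which contains $U_c(x)=cx$ and is compact in the product topology. The continuous map $(U_c)\lmto(\mL U_c-\mL U_c(0))$ preserves this set, so it has a fixed point by the Schauder-Tychonoff theorem. Then $\mL U_c-U_c$ is a constant, and iterating $\mL$ shows that this constant is $-\alpha(c)$.
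\end{proof}

We fix such a family. Note that $0\leq U_{c'}-U_c\leq c'-c$ on $[0,1]$ for $c<c'$.

\subsection{}\label{defect}
The function
$$
\Delta_c(x,x')=S(x,x')+U_c(x)-U_c(x')+\alpha(c)
$$
is non-negative. Let $\omega\in\Rm$, and let $g$ be a Borel function such that $g(\theta)-\theta$ is bounded and periodic. Since $U_c(g(\theta))-c\theta$ is periodic, we have
\begin{equation}\label{percival}
0\leq\int_0^1\Delta_c(g(\theta),g(\theta+\omega))\,d\theta=\int_0^1S(g(\theta),g(\theta+\omega))\,d\theta-c\omega+\alpha(c).
\end{equation}
For $c\in I$, $\omega=\rho(c)$ and any $c'$, this and \ref{facts} $iv.$ give
\begin{equation}\label{taylor}
\int_0^1\Delta_{c'}(h_c(\theta),h_c(\theta+\omega))\,d\theta=\alpha(c')-\alpha(c)-(c'-c)\rho(c).
\end{equation}
Taking $c'=c$ and using right continuity, we see that $\Delta_c(h_c(\theta),h_c(\theta+\omega))=0$ for all $\theta$.

\subsection{}\label{dependence}
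It is clear from \ref{defalpha} that $V\lmto\alpha_{S+V}(c)$ is convex, and $1$-Lipschitz for the uniform norm. By choosing successive minimizers in $\mL U_c=U_c-\alpha(c)$, we obtain sequences $x_0,\dots,x_n$ with steps bounded by $D$, for which the sum in \ref{defalpha} is $-n\alpha_S(c)+O(1)$. Using them as test sequences for another generating function $S'$, we get
\begin{equation}\label{stab}
\alpha_{S'}(c)\geq\alpha_S(c)-\sup_{|x'-x|\leq D}|S'(x,x')-S(x,x')|.
\end{equation}

\section{Entropy solutions and area}\label{E}

\subsection{}\label{y}
Let $y(c,x)$ be the right derivative of $U_c$ at $x$. For the Frenkel-Kontorova chain, $y(c,\cdot)$ is a time-periodic entropy solution of the periodically kicked Burgers equation. The function $y$ is Borel and non-decreasing in $c$, and its average in $x$ is $c$. Hence
$$
\|y(c',\cdot)-y(c,\cdot)\|_{L^1(\Tm)}=|c'-c|.
$$
Let $c\in I$, let $(x,p)\in K_{\rho(c)}$, and let $x'$ be the next term of the corresponding minimal sequence. The semi-concave function $\Delta_c(\cdot,x')$ reaches its minimum $0$ at $x$. So $U_c$ is differentiable at $x$, and $y(c,x)=-\partial_1S(x,x')=p$. The functions $U_{c'}$ are uniformly semi-concave and converge to $U_c$ as $c'\to c$. It follows that $y(\cdot,x)$ is continuous at $c$.

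\subsection{}\label{derivative}
The derivative of $U_c$ with respect to $c$ is a semi-conjugacy to the rotation. This principle is familiar from the integrable case, see \cite{AZ1} and \cite{EG}.

\begin{stmt}{Proposition}
If $c\in I$ and $x\in\Rm$, then $c'\lmto U_{c'}(x)$ is differentiable at $c$, with derivative $\Psi_c(x)$.
\end{stmt}

\begin{proof}
Write $h=h_c$, $\omega=\rho(c)$ and $Q=(U_{c'}-U_c)/(c'-c)$. The function $Q$ is non-decreasing, $Q(0)=0$ and $Q(x+1)=Q(x)+1$. Subtracting $\Delta_c$ from $\Delta_{c'}$ gives
$$
Q(h(\theta+\omega))-Q(h(\theta))=\frac{\alpha(c')-\alpha(c)}{c'-c}-\frac{\Delta_{c'}(h(\theta),h(\theta+\omega))}{c'-c}.
$$
By (\ref{taylor}), the right hand side converges to $\omega$ in $L^1(\Tm)$ as $c'\to c$. By Helly's theorem, each sequence $c'\to c$ has a subsequence along which $Q\circ h$ converges pointwise to a non-decreasing function $\Theta$. The periodic function $\Theta(\theta)-\theta$ is almost everywhere invariant under the rotation by $\omega$. So it is equal to a constant $a$ almost everywhere, and then everywhere by monotonicity. Since $h(\Psi_c(x)-\delta)\leq x\leq h(\Psi_c(x)+\delta)$ for all $\delta>0$, we get $Q(x)\to\Psi_c(x)+a$. Taking $x=0$ shows that $a=0$.
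\end{proof}

In particular $\Psi_c(x)$ is Borel in $(c,x)$. So is $h_c(\theta)=\max\{x:\Psi_c(x)\leq\theta\}$ in $(c,\theta)$. The length of the largest gap is a Borel function of $c$, and $\mC$ is a Borel set.

\subsection{}\label{area}
Let $\nu_x$ be the Stieltjes measure of the monotone function $y(\cdot,x)$, and let $m$ be the measure $\nu_x(dc)\,dx$ on $\Tm\times\Rm$. For each $c$ we have $y(c+,x)=y(c,x)$ for almost all $x$. Hence, for $0\leq a\leq1$,
$$
m\big([0,a)\times(c,c']\big)=U_{c'}(a)-U_c(a).
$$
The function $c\lmto U_c(a)$ is Lipschitz, and its derivative on $I$ is $\mu_c([0,a))$. We conclude that
\begin{equation}\label{disint}
m=\mu_c(dx)\,dc\qquad\text{on }\Tm\times I.
\end{equation}

\begin{stmt}{Proposition}
For each Borel set $E\subset I$, the union of the sets $K_{\rho(c)}$, $c\in E$, is measurable and has area $|E|$.
\end{stmt}

\begin{proof}
Set $\gamma(x,p)=\inf\{c:y(c,x)\geq p\}$. On the set where $\gamma$ is finite, the map $(x,p)\lmto(x,\gamma(x,p))$ sends the area to $m$. So the set $\{\gamma\in E\}$ has area $|E|$. By (\ref{disint}), at almost every point of this set, $x$ belongs to the support of $\mu_c$, where $c=\gamma(x,p)$. We have $y(c-,x)\leq p\leq y(c+,x)$, and \ref{y} then shows that $(x,p)\in K_{\rho(c)}$.

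Conversely, let $(x,p)\in K_{\rho(c)}$ with $c\in E$, so that $p=y(c,x)$. Then $\gamma(x,p)=c$, unless $p=y(q,x)$ for some rational number $q$. These exceptions lie on countably many graphs, which have zero area.
\end{proof}

\subsection{}\label{ac}
\begin{stmt}{Proposition}
For almost every $c\in I$, the measure $\mu_c$ is absolutely continuous.
\end{stmt}

\begin{proof}
We first recall the estimate of Evans and Gomes. Let $c\in I$, $|c'-c|\leq1$, $x=h_c(\theta)$ and $x'=h_c(\theta+\rho(c))$. Set
$$
q=y(c',x)+\partial_1S(x,x')=y(c',x)-y(c,x).
$$
There is a constant $M$, independent of $\theta$ and $c'$, such that $|q|\leq M$ and
$$
0\leq\Delta_{c'}(x+s,x')\leq\Delta_{c'}(x,x')+qs+Ms^2/2\qquad\text{for }|s|\leq1.
$$
The choice $s=-q/M$ gives $q^2\leq2M\Delta_{c'}(x,x')$. By (\ref{taylor}),
$$
\int_\Tm|y(c',x)-y(c,x)|^2\,d\mu_c(x)\leq2M\big(\alpha(c')-\alpha(c)-(c'-c)\rho(c)\big).
$$
For almost every $c$, the monotone function $\rho$ has a finite derivative at $c$, and the right hand side is $O((c'-c)^2)$. By Fatou's lemma, the function
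$$
\sigma(x,c)=\liminf_{n\to\infty}\ n\big(y(c+1/n,x)-y(c-1/n,x)\big)
$$
is then finite for $\mu_c$-almost all $x$. In view of (\ref{disint}), it is finite $m$-almost everywhere on $\Tm\times I$.

On the other hand, the singular part of $\nu_x$ is carried by the set of points where the symmetric derivative of $\nu_x$ is infinite (\cite{R}, Theorem 7.15), and $\sigma(x,c)=\infty$ at these points. So the restriction of $\nu_x$ to $I$ is absolutely continuous for almost all $x$. The restriction of $m$ to $\Tm\times I$ therefore has a density with respect to $dx\,dc$. Comparing with (\ref{disint}) ends the proof.
\end{proof}

\section{Sliding along a cantorus}\label{slide}

We now estimate from below the response of $\alpha$ to a change of potential.

\subsection{}\label{runs}
Fix $R>0$ and $\eta\in(0,1)$, and let $\eps>0$ satisfy $\eps^{3/4}<\eta$. For $c\in I\cap[-R,R]$, we write $h=h_c$, $\omega=\rho(c)$ and
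$$
w(\theta)=h(\theta+\eps)-h(\theta).
$$
This function is positive and periodic, and its integral over $\Tm$ is $\eps$. Hence the subsets
$$
P=\{w\geq\eta\}\ \subset\ B=\{w>\eps^{3/4}\}
$$
of $\Tm$ satisfy $|P|\leq\eps/\eta$ and $|B|\leq\eps^{1/4}$. Let $A$ be the set of points which are joined to $P$ by a piece of orbit of the rotation contained in $B$. That is, $\theta\in A$ if there is $n\in\Zm$ such that $\theta+n\omega\in P$ and $\theta+i\omega\in B$ for all $i$ between $0$ and $n$, ends included. We have $P\subset A\subset B$. Viewing $A$ as a periodic subset of $\Rm$, we define
$$
\vartheta_{c,\eps}(x)=\frac1\eps\,\big|A\cap[\Psi_c(x)-\eps,\Psi_c(x)]\big|.
$$
This function is periodic in $x$ and Borel in $(c,x)$.

\subsection{}\label{sliding}
\begin{stmt}{Proposition}
i. We have $0\leq\vartheta_{c,\eps}\leq1$ and $\int\vartheta_{c,\eps}\,d\mu_c\leq\eps^{1/4}$. On each gap of length at least $\eta$, we have $\vartheta_{c,\eps}=1$.\\
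ii. There is a constant $M$, which depends only on $S$, $R$ and $\eta$, such that for all $W\in C^2(\Tm)$,
$$
\alpha_{S+W}(c)\geq\alpha_S(c)-\int W\,d\mu_c+\eps\left|\int_\Tm W'\vartheta_{c,\eps}\,dx\right|-M\eps^{5/2}.
$$
\end{stmt}

\begin{proof}
The image of $\mu_c$ by $\Psi_c$ is $d\theta$, so that $\int\vartheta_{c,\eps}\,d\mu_c=|A|\leq\eps^{1/4}$. If $h$ has a jump of size at least $\eta$ at $\theta_0$, then $[\theta_0-\eps,\theta_0)\subset P$, and $\Psi_c=\theta_0$ on the corresponding gap. This proves $i$.

Let $Y$ be the set of $\theta\in\Tm$ such that exactly one of the points $\theta$ and $\theta+\omega$ is in $A$. The point which is not in $A$ is not in $B$ either. By (\ref{lip}), we thus have
\begin{equation}\label{small}
w(\theta)\,w(\theta+\omega)\leq\Lambda\eps^{3/2}\qquad\text{on }Y.
\end{equation}
Let us bound $|Y|$. Consider the map which sends a point of $P$ to the last point of its forward orbit before the first exit from $B$, when there is such an exit. It is a translation on each of countably many disjoint Borel subsets of $P$, and its image contains $A\setminus(A-\omega)$. So this last set has measure at most $|P|$. The set $(A-\omega)\setminus A$ has the same measure, hence
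\begin{equation}\label{few}
|Y|\leq2\eps/\eta.
\end{equation}

We consider two test functions,
$$
g_+=h+1_Aw\qquad\text{and}\qquad g_-=h+(1-1_A)w.
$$
If $\theta\notin Y$, then $(g_\pm(\theta),g_\pm(\theta+\omega))$ is one of the pairs $(h(\theta),h(\theta+\omega))$ and $(h(\theta+\eps),h(\theta+\eps+\omega))$. The function $\Delta_c$ vanishes at both, by \ref{defect}. If $\theta\in Y$, it is one of the two other corners of the rectangle
$$
[h(\theta),h(\theta+\eps)]\times[h(\theta+\omega),h(\theta+\eps+\omega)].
$$
The values of $\Delta_c$ at these two corners are non-negative, and their sum is the integral of $-\partial_{12}S$ over the rectangle. On this rectangle $|x'-x|\leq|\omega|+2$, so that $\partial_{12}S$ is bounded in terms of $S$ and $R$. With (\ref{small}) and (\ref{few}), we get
$$
\int_0^1\Delta_c(g_\pm(\theta),g_\pm(\theta+\omega))\,d\theta\leq M\eps^{5/2}.
$$
We apply the inequality in (\ref{percival}) to $S+W$, and the equality to $S$. This gives
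$$
\alpha_{S+W}(c)\geq\alpha_S(c)-M\eps^{5/2}-\int_0^1W(g_\pm(\theta))\,d\theta.
$$

It remains to compute the last integral. For a given $x$, the set of $\theta$ such that $h(\theta)<x<h(\theta+\eps)$ is the interval $[\Psi_c(x)-\eps,\Psi_c(x)]$, up to its ends. By Fubini's theorem and periodicity,
$$
\int_{A\cap[0,1)}\big(W(h(\theta+\eps))-W(h(\theta))\big)\,d\theta=\eps\int_\Tm W'\vartheta_{c,\eps}\,dx.
$$
The integral of the same function over the whole of $[0,1)$ is zero. Therefore
$$
\int_0^1W(g_\pm(\theta))\,d\theta=\int W\,d\mu_c\pm\eps\int_\Tm W'\vartheta_{c,\eps}\,dx,
$$
and we obtain $ii.$ by choosing the better sign.
\end{proof}

\subsection{}\label{corner}
A single class $c$ provides only one linear form in $W$. We get more by integrating in $c$. Set
$$
\Phi_R(S)=\int_{-R}^R\alpha_S(c)\,dc.
$$
For a finite set $J$ of indices, let $\mW_J$ be the space spanned by the $e_i$, $i\in J$. We denote by $\|\cdot\|$ the Euclidean norm of the coefficients on $\mW_J$, and also its dual norm.

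\begin{stmt}{Proposition}
Assume that $S$ is not complete, and let $n\geq1$. There are positive integers $R$ and $j$, and a set $J$ of $n$ indices, with the following property. For infinitely many numbers $\eps$ of the form $2^{-l}$, $l\geq1$, there is a linear form $\lambda$ on $\mW_J$ such that $\|\lambda\|\leq j$ and
\begin{equation}\label{cone}
\Phi_R(S+W)\geq\Phi_R(S)+\lambda(W)+\frac\eps j\|W\|-j\eps^{5/2}\qquad\text{for all }W\in\mW_J.
\end{equation}
\end{stmt}

\begin{proof}
By \ref{ac} and \ref{hull}, we can find an integer $R$, a number $\eta\in(0,1)$ and a Borel set $E\subset I\cap[-R,R]$ of positive measure with two properties. For each $c\in E$, the measure $\mu_c$ is absolutely continuous, and there is a point $\theta_c$ such that $h_c$ has jumps of size at least $\eta$ at $\theta_c$ and at $\theta_c+\rho(c)$.

Let $L^1_0$ be the space of integrable functions on $\Tm$ with zero average. On this space, we consider the semi-norms
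$$
N_\eps(f)=\int_E\left|\int_\Tm f\vartheta_{c,\eps}\,dx\right|dc\ \leq\ |E|\,\|f\|_{L^1}.
$$
They are equi-Lipschitz and $L^1_0$ is separable. So they converge pointwise to a continuous semi-norm $N$ along a subsequence of $\eps=2^{-l}$. From now on, $\eps$ is taken in this subsequence.

We claim that the kernel $Z$ of $N$ has infinite codimension in $L^1_0$. Assume that it does not. Then the space $F$ of functions of $L^\infty(\Tm)$ which annihilate $Z$ has finite dimension. Let $(f_i)$ be a dense sequence in $Z$. Since $N_\eps(f_i)\to0$, there is a further subsequence along which, for almost all $c\in E$,
$$
\int_\Tm f_i\vartheta_{c,\eps}\,dx\lto0\qquad\text{for all }i.
$$
Fix such a class $c$, and let $\vartheta$ be a weak$^*$ cluster point of $\vartheta_{c,\eps}$ along this subsequence. Then $\vartheta\in F$. By \ref{sliding} $i.$, the function $\vartheta$ is non-negative, and it is equal to $1$ almost everywhere on each gap of length at least $\eta$. Since $\mu_c$ has a density in $L^1$, we also have $\int\vartheta\,d\mu_c=0$.

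Let $x$ be one of the two points $h_c(\theta_c-)$ and $h_c((\theta_c+\rho(c))-)$. It is the left end of a gap on which $\vartheta=1$. Each interval $(x-\delta,x)$ has positive $\mu_c$ measure, because $h_c$ is strictly increasing. So it contains a set of positive Lebesgue measure on which $\vartheta=0$. By the Lemma below, $x$ belongs to a countable set which depends only on $F$. Our two points are consecutive terms of a minimal sequence of rotation number $\rho(c)$. They determine this sequence, hence $\rho(c)$, hence $c$. So $E$ is countable up to a null set. This contradiction proves the claim.

The derivatives $e_i'$ span a dense subspace of $L^1_0$. Their classes thus span a dense subspace of the infinite dimensional normed space $(L^1_0/Z,N)$, and we can select $n$ of them which are linearly independent. This defines a set $J$ such that $W\lmto N(W')$ is a norm on $\mW_J$. The convergence of $N_\eps(W')$ is uniform on the unit sphere of $\mW_J$. Hence there is $\kappa>0$ such that $N_\eps(W')\geq\kappa\|W\|$ on $\mW_J$ for all small $\eps$ in the subsequence. Integrating \ref{sliding} $ii.$ over $E$, we get
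$$
\int_E\alpha_{S+W}(c)\,dc\geq\int_E\alpha_S(c)\,dc-\int_E\int W\,d\mu_c\,dc+\kappa\eps\|W\|-2RM\eps^{5/2}.
$$
The integral of $\alpha_{S+W}(c)$ over $[-R,R]\setminus E$ is a convex function of $W\in\mW_J$, by \ref{dependence}. It lies above an affine function which agrees with it at $W=0$. Adding the two inequalities gives (\ref{cone}), with a form $\lambda$ which does not depend on $\eps$, as soon as $j$ is large enough.
\end{proof}

\begin{stmt}{Lemma}
Let $F$ be a finite dimensional subspace of $L^\infty(\Tm)$. There are at most countably many points $x\in\Rm$ for which some element of $F$ is almost everywhere constant on an interval $(x,x+\delta)$, but on no neighborhood of $x$.
\end{stmt}

\begin{proof}
For $s\in\Qm$ and $a<s$, let $d_s(a)$ be the dimension of the space of elements of $F$ which are almost everywhere constant on $(a,s)$. The function $d_s$ is non-decreasing, bounded and integer valued, so it has finitely many discontinuities. If $x$ is as in the statement and $s\in(x,x+\delta)$ is rational, then $d_s(a)<d_s(x)$ for all $a<x$. Hence $x$ is one of these discontinuities.
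\end{proof}

\section{Families of twist maps}\label{fam}

We now show that (\ref{cone}) can hold only for a very small set of potentials, even when $S$ is allowed to vary in a family. Let $S_t$, $t\in\Rm^d$, be a family, and set
$$
n=5d+1.
$$

\subsection{}\label{bad}
Fix positive integers $R$ and $j$, and a set $J$ of $n$ indices. For $0<\eps<1$, let $\mB_\eps$ be the set of potentials $V$ with $\|V\|_{C^2}\leq j$ for which there exist a parameter $t$ with $|t|\leq j$, and a linear form $\lambda$ on $\mW_J$ with $\|\lambda\|\leq j$, such that (\ref{cone}) holds for $S=S_t+V$. We say that $(t,\lambda)$ is a witness for $V$.

The constant $D$ of \ref{LO} is uniform for $|c|\leq R$, $|t|\leq j$ and $V$ in a bounded subset of $C^2(\Tm)$. By (\ref{stab}), the function $\Phi_R(S_t+V)$ is continuous in $(t,V)$, and there is a constant $L$ such that
\begin{equation}\label{tlip}
|\Phi_R(S_t+V)-\Phi_R(S_{t'}+V)|\leq L|t-t'|\qquad\text{for }|t|,|t'|,\|V\|_{C^2}\leq j.
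\end{equation}
Since the witnesses range in a compact set, $\mB_\eps$ is closed in $C^2(\Tm)$.

\begin{stmt}{Proposition}
There is a constant $C$, independent of $\eps$, such that the intersection of $\mB_\eps$ with any affine space $V_0+\mW_J$ has $n$-dimensional Lebesgue measure at most $C\eps^{1/2}$.
\end{stmt}

\begin{proof}
Let $V_1$ and $V_2$ be two points of this intersection, and let $W=V_2-V_1$. Assume that they have witnesses $(t_1,\lambda_1)$ and $(t_2,\lambda_2)$ such that
\begin{equation}\label{cell}
|t_1-t_2|\leq\eps^{5/2}\qquad\text{and}\qquad\|\lambda_1-\lambda_2\|\leq\eps/j.
\end{equation}
We write (\ref{cone}) at each of the two points:
\begin{align*}
\Phi_R(S_{t_1}+V_2)&\geq\Phi_R(S_{t_1}+V_1)+\lambda_1(W)+\frac\eps j\|W\|-j\eps^{5/2},\\
\Phi_R(S_{t_2}+V_1)&\geq\Phi_R(S_{t_2}+V_2)-\lambda_2(W)+\frac\eps j\|W\|-j\eps^{5/2}.
\end{align*}
Adding these inequalities and using (\ref{tlip}) and (\ref{cell}), we obtain
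$$
2L\eps^{5/2}\geq\frac\eps j\|W\|-2j\eps^{5/2},\qquad\text{that is}\qquad\|W\|\leq2j(L+j)\,\eps^{3/2}.
$$
The set of possible witnesses can be covered by $O(\eps^{-5d/2-n})$ cells, in each of which any two points satisfy (\ref{cell}). The potentials of $V_0+\mW_J$ which have a witness in a given cell form a set of diameter $O(\eps^{3/2})$. The total measure is therefore
$$
O\big(\eps^{3n/2-n-5d/2}\big)=O\big(\eps^{1/2}\big).\qedhere
$$
\end{proof}

\subsection{}\label{proofi}
Let us prove part $i.$ of Theorem \ref{main}. Let $\mB(R,j,J)$ be the Borel set of potentials which belong to $\mB_{2^{-l}}$ for infinitely many $l$. By Proposition \ref{bad} and the Borel-Cantelli lemma, it meets each affine space parallel to $\mW_J$ in a null set.

Let $V$ be a random potential. Its component $\sum_{i\in J}\xi_ie_i$ has a density on $\mW_J$, and it is independent of the rest of the series. By Fubini's theorem, $V$ belongs to $\mB(R,j,J)$ with probability zero. There are countably many triples $(R,j,J)$, so almost surely $V$ belongs to none of these sets.

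Now if $V\notin\mG$, then $S_t+V$ is not complete for some $t$, and Proposition \ref{corner} applies to this generating function. Its conclusion remains true when $j$ is increased, so we can assume that $j\geq|t|$ and $j\geq\|V\|_{C^2}$. Then $V\in\mB(R,j,J)$. This proves $i$. \qed

\subsection{}\label{Gdelta}
Let us prove part $ii.$ For an integer $l\geq1$, let $X_l(S)$ be the set of points $(x,p)$ with $|p|\leq l$ whose orbit is minimal and has a projection which avoids some open arc of $\Tm$ of length $1/l$. The union of the sets $X_l(S)$ contains all the cantori.

Conversely, almost every point of this union lies in a cantorus. Indeed, by \ref{facts} $i.$, the minimal orbits with $|\omega|\leq R$ form a compact invariant set. Since $\phi$ preserves the area, almost all of its points are recurrent. The periodic minimal orbits have zero area, by \ref{facts} $ii$. The other recurrent minimal orbits are dense in some $K_\omega$, and this set cannot be a circle if an arc is avoided. With Proposition \ref{area}, we conclude that $S$ is complete if and only if $|X_l(S)|=0$ for all $l$. The same argument shows that, if $S$ is complete, almost every minimal orbit lies on an invariant circle.

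The set of triples $(t,V,z)$ such that $z\in X_l(S_t+V)$ is closed, because minimality and the avoidance of an open arc of given length pass to the limit. As $X_l$ is contained in a fixed compact set, the function $(t,V)\lmto|X_l(S_t+V)|$ is upper semi-continuous on $\Rm^d\times C^2(\Tm)$. Hence
$$
\mG=\bigcap_{l,j\geq1}\big\{V\ :\ |X_l(S_t+V)|<1/j\ \text{ for all }|t|\leq j\big\}
$$
is a countable intersection of open subsets of $C^2(\Tm)$, and its trace on $C^r(\Tm)$ is a $G_\delta$. To see that this trace is dense, fix $V_0\in C^r(\Tm)$ and apply $i.$ to the family $S_t+V_0$ and to the random potential described in \ref{family}, with $\delta$ small. \qed

\subsection{}
We finally prove Corollary \ref{cor}. For the second family, it is a special case of Theorem \ref{main}. For the first one, observe that multiplying a generating function by $k>0$ does not change the minimal sequences, and that $\alpha_{kS}(c)=k\alpha_S(c/k)$. Completeness is thus preserved by this operation. We have
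$$
\frac12(x'-x)^2+kV(x)=k\Big(\frac{e^t}2(x'-x)^2+V(x)\Big),\qquad e^t=\frac1k,
$$
so the Theorem, applied to the family $S_t=e^t(x'-x)^2/2$, settles all the values $k>0$ at once. For $k<0$ we use the random potential $-V$. For $k=0$ there is no cantorus. \qed

\end{document}
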